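\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=30mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorema}{Theorem}
\newtheorem{corol}[theorema]{Corollary}
\newtheorem{conje}[theorema]{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Epi}{\mathrm{Epi}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathbf G}
\newcommand{\CB}{\mathbf C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
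\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bY}{\overline{\mathcal Y}}
\newcommand{\eps}{\epsilon}
\newcommand{\spmatrix}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

\begin{document}

\title[Nielsen classes of typical presentations]{Nielsen classes of typical presentations of finite simple groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a finite simple group of Lie type of bounded rank. We prove that, outside a set of density tending to zero, two generating pairs of $S$ are Nielsen equivalent exactly when their commutators in the Schur cover are conjugate up to inversion. This determines asymptotically the components of the moduli space of elliptic curves with $S$-structures. We also prove the corresponding theorem for closed surfaces of every genus $g\ge3$, and of genus $2$ when $S\ne\PSL_2(q)$.
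\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper contains two theorems on typical generators of finite simple groups of Lie type. Throughout, $\GG$ is a simple, simply connected algebraic group of rank $r$, $F$ is a Steinberg endomorphism, $G=\GG^F$ has center $Z$, and $S=G/Z$ is simple. We write $q$ for the field parameter, normalized so that $q^2$ is an odd power of $2$ or $3$ for the Suzuki and Ree groups.

Let $F_2$ be the free group on $a,b$. Given a homomorphism $\varphi:F_2\to S$, lift $\varphi(a),\varphi(b)$ to $x,y\in G$ and put
$$c(\varphi):=[x,y]=xyx^{-1}y^{-1}\in G.$$
This does not depend on the lifts. Let $\Aut^+(F_2)$ be the group of automorphisms of determinant $1$ on $F_2/F_2'$.

\begin{theorema}\label{main1}
There are $C,\delta>0$, depending only on $r$, and an $\Aut(F_2)$-invariant set $\cX\subseteq\Epi(F_2,S)$ with
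$$|\cX|\ge(1-Cq^{-\delta})\,|S|^2,$$
such that $\varphi,\psi\in\cX$ lie in the same $\Aut^+(F_2)$-orbit if and only if $c(\varphi)$ and $c(\psi)$ are conjugate in $G$. They are Nielsen equivalent, i.e.\ lie in the same $\Aut(F_2)$-orbit, if and only if $c(\varphi)$ is conjugate to $c(\psi)^{\pm1}$.
\end{theorema}

Let $\Pi_g$ be the fundamental group of a closed oriented surface of genus $g$. Lifting the images of the standard generators in the same way, we attach to each homomorphism $\Pi_g\to S$ its \emph{Schur invariant} $\prod_{i=1}^g[x_i,y_i]\in Z$.

\begin{theorema}\label{main2}
Suppose that $g\ge3$, or that $g=2$ and $r\ge2$. There are $C,\delta>0$, depending only on $r$ and $g$, with the following property. For each $\zeta\in Z$, a single $\Aut^+(\Pi_g)$-orbit of epimorphisms contains a proportion at least $1-Cq^{-\delta}$ of all homomorphisms $\Pi_g\to S$ with Schur invariant $\zeta$.
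\end{theorema}

Both theorems hold in every characteristic and for all twisted types.

The motivation comes from non-congruence modular curves. Following Chen, Lubotzky and Tiep \cite{CLT2}, call an epimorphism $\varphi:F_2\to S$ a \emph{presentation} of $S$. Let $\Gamma_\varphi$ be the stabilizer of its class in $\Epi(F_2,S)/\Inn(S)$ under $\Out^+(F_2)\cong\SL_2(\Z)$. The modular curves of the groups $\Gamma_\varphi$ are the components of the moduli stack $\cM(S)$ of elliptic curves with an $S$-cover branched only over the origin \cite{Ch18}. In \cite{CLT2} it is shown that every non-abelian finite simple group has a presentation with $\Gamma_\varphi$ totally non-congruence, and a conjecture is made about typical presentations. Underlying any study of these curves is the problem of determining the components of $\cM(S)$, that is, the $\SL_2(\Z)$-orbits on presentations. Chen singles it out as a basic problem of the subject \cite[\S1.3]{Ch25}. He notes in \cite[\S1.1]{Ch26} that, apart from $\SL_2(p)$, there has been no general description of the components even conjecturally.

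By a classical observation of Nielsen and Higman, the conjugacy class of $c(\varphi)$ is constant on $\Aut^+(F_2)$-orbits, and is inverted by automorphisms of determinant $-1$. Guralnick and Pak \cite{GP} and Garion and Shalev \cite{GS} used commutators to show that there are many orbits. Whether there are further invariants has been studied for $\SL_2$, where McCullough and Wanderley conjectured that there are none \cite{MW}. Bourgain, Gamburd and Sarnak found a giant orbit among the pairs in $\SL_2(p)$ with commutator of trace $-2$ \cite{BGS}. After work of Chen \cite{Ch24}, Martin \cite{Mar} and Kingsbury-Neuschotz \cite{KN}, the conjecture was proved for all large primes $p$ in \cite{Ch26}. For $\SL_2(p)$ this is sharper than Theorem \ref{main1}. These works rest on the explicit equation of the Markoff surfaces. When $r\ge2$, we know of no earlier result showing that the orbit of a typical presentation contains even a positive proportion of the presentations with the same invariant. Theorem \ref{main1} gives the following picture.

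\begin{corol}\label{cor}
There is $\delta>0$, depending only on $r$, such that all but $O_r(q^{-\delta}|S|^2)$ presentations $\varphi$ of $S$ satisfy
$$[\SL_2(\Z):\Gamma_\varphi]=\bigl(1+O_r(q^{-\delta})\bigr)\frac{|S|}{q^r}.$$
They belong to $(1+O_r(q^{-\delta}))q^r$ components of $\cM(S)_{\overline\Q}$. Each of these is determined by the class of $c(\varphi)$, and is defined over the cyclotomic field $\Q(e^{2\pi i/m})$, where $m$ is the order of $c(\varphi)$.
\end{corol}

As for Theorem \ref{main2}, Dunfield and Thurston proved that the Schur invariant classifies the orbits when $g$ is large in terms of $S$ \cite[\S6]{DT}. Lubotzky suggested that $g\ge3$, or perhaps $g\ge2$, should suffice \cite{Lub}. This fails for certain special epimorphisms \cite{FL}, and Theorem \ref{main2} shows that in bounded rank it is true for almost all of them. Our two theorems are finite analogues of the ergodicity theorems of Goldman \cite{Gol} and Pickrell and Xia \cite{PX} for compact Lie groups. The latter imply that the generic orbit in a fiber of the commutator map over $\mathbb C$ is Zariski dense \cite[Lemma 4.0.1]{Ban}. Over finite fields density is not enough, since an invariant finite cover of the fiber would produce a new invariant. Most of our work goes into excluding such covers.

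Our method does not reach alternating groups or groups of unbounded rank. We propose the following.

\begin{conje}
For every non-abelian finite simple group $S$, with Schur cover $G$, the conclusion of Theorem \ref{main1} holds for a set $\cX$ such that $|\cX|/|S|^2\to1$ as $|S|\to\infty$.
\end{conje}

\textbf{Organization of the paper.} In \S\ref{s:sharp} we discuss the hypotheses and some open questions, and in \S\ref{s:cor} we deduce Corollary \ref{cor}. The proof is outlined in \S\ref{s:outline}. A general mixing criterion is proved in \S\ref{s:chains}. Theorem \ref{main1} is proved in \S\S\ref{s:geom}--\ref{s:nielsen}, and Theorem \ref{main2} in \S\ref{s:genus}.

\section{Sharpness and further research directions}\label{s:sharp}

An exceptional set is unavoidable. The groups $\PSL_3(q)$ and $\PSU_3(q)$ have, for large $q$, presentations with characteristic kernel \cite{CLT1}, and for these $\Gamma_\varphi$ has index at most $|\Out(S)|$. Surface groups also have simple characteristic quotients of Lie type, of fixed rank and with $q$ unbounded \cite{FL}.

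The case excluded from Theorem \ref{main2} is a real exception. Let $S=\PSL_2(q)$ with $q$ odd, $g=2$ and $\zeta=1$. The hyperelliptic involution is central in the mapping class group and acts trivially on $\SL_2$-characters. So it conjugates each epimorphism by an element of $\PGL_2(q)$, whose class modulo $S$ is constant on orbits. If the first handle $(x,y)$ generates, this class is that of $xy-yx$, a matrix of determinant $2-\tr[x,y]$. Hence both classes occur with density close to $1/2$.

Here are three questions that we leave open.
\begin{enumerate}[(i)]
\item Is there a giant orbit over \emph{every} regular class of $G$, when $r\ge2$ and $q$ is large? Rational classes would then give components of $\cM(S)$ defined over $\Q$.
\item For $q$ prime, is the exceptional set in Theorem \ref{main1} contained in a proper subvariety of bounded degree?
\item Does $\SL_2(\Z)$ act on each giant orbit, modulo its stabilizer in $\Aut(S)$, as an alternating or symmetric group once the action of $-I$ is factored out?
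\end{enumerate}

\section{Theorem \ref{main1} implies Corollary \ref{cor}}\label{s:cor}

From now on $q$ is large in terms of $r$. Implied constants depend only on $r$, as does the exponent $\delta>0$, which may decrease from line to line. Finite sets carry the uniform probability measure, and $\|\cdot\|$ is the $L^2$-norm. \emph{Regular} will mean regular semisimple. Since $\GG$ is simply connected, the centralizer of a regular element is a maximal torus, and semisimple elements of $G$ that are conjugate in $\GG$ are conjugate in $G$.

We use the following standard estimates. The maximal tori of $G$ have order between $(q-1)^r$ and $(q+1)^r$, the non-regular elements have density $O(q^{-1/2})$, and $G$ has $O(q^r)$ conjugacy classes \cite{Car,FuG}. The pairs that fail to generate $S$ have density $O(q^{-1})$ \cite{LS}. Every non-trivial irreducible character $\chi$ of $G$ satisfies
\begin{equation}\label{e:chars}
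\chi(1)\gg q^r,\qquad |\chi(z)|\ll q^{-1/2}\chi(1)\quad(z\in G\smallsetminus Z),
\end{equation}
by \cite{LaS} and \cite{Gl}. Put $\nu(c):=|\{(x,y)\in G^2:[x,y]=c\}|/|G|$. By Frobenius' formula $\nu=\sum_\chi\chi/\chi(1)$, so, as in \cite{GS},
\begin{equation}\label{e:nu}
\|\nu-1\|^2=\sum_{\chi\ne1}\chi(1)^{-2}\ll q^{-1}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\cX$ and $\delta\le1/2$ as in Theorem \ref{main1}, and let $\eps=q^{-\delta/2}$. For a class $\cK$ of $G$, let $\Omega_\cK$ be the set of homomorphisms $\varphi:F_2\to S$ with $c(\varphi)\in\cK$. Call $\cK$ \emph{typical} if it is regular, $|\nu-1|\le\eps$ on $\cK$, and $|\cX\cap\Omega_\cK|\ge(1-\eps)|\Omega_\cK|$. By \eqref{e:nu} and Markov's inequality, the typical classes cover a proportion $1-O(\eps)$ of $G$, and their sets $\Omega_\cK$ cover a proportion $1-O(\eps)$ of all homomorphisms. So there are $(1+O(\eps))q^r$ typical classes.

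For typical $\cK$, the set $\cX\cap\Omega_\cK$ is one $\Aut^+(F_2)$-orbit, on which $\Inn(S)$ acts freely. For $\varphi$ in it,
$$[\SL_2(\Z):\Gamma_\varphi]=\frac{|\cX\cap\Omega_\cK|}{|S|}=(1+O(\eps))\frac{|\cK|\,|G|}{|Z|^2|S|}=(1+O(\eps))\frac{|S|}{q^r}.$$
The natural map $\cM(G)\to\cM(S)$ is surjective and defined over $\Q$. By the branch cycle lemma, the Galois group of $\Q$ acts on the commutator classes of the components of $\cM(G)$ through the cyclotomic character; see \cite[\S2]{Ch24}. An automorphism of $\overline\Q$ fixing $e^{2\pi i/m}$ therefore takes the component of $\varphi$ to one with the same degree and the same class $\cK$. As $\eps<1/2$, there is only one such component.
\end{proof}

\section{Giant orbits on generating pairs}\label{s:outline}

The Nielsen moves $(x,y)\mapsto(x,yx)$ and $(x,y)\mapsto(xy,y)$ fix $[x,y]$. So do the \emph{torus moves}
$$(x,y)\mapsto(x,yt),\quad t\in\CB(x),\qquad\qquad(x,y)\mapsto(xs,y),\quad s\in\CB(y),$$
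which are the algebraic form of Goldman's twist flows. The proof of Theorem \ref{main1} has three parts.
\begin{enumerate}[(A)]
\item \emph{A finite cover of the generic commutator fiber that splits along both kinds of torus moves is trivial.} Letting $t$ tend to infinity degenerates $\CB(yt)$ to a torus that is easy to describe. This transfers the cover to a flag variety, where we show that it has no branch divisor.
\item \emph{The torus moves mix the finite commutator fibers, with a power saving in $q$.} By (A), the long chains of moves joining two generic pairs form an irreducible variety, and we count its points.
\item \emph{The Nielsen moves have the same large orbits as the torus moves.} The two kinds of moves agree at those $x$ that generate their centralizer modulo $Z$. Such elements have density $\gg1/\log q$, which the power saving in (B) can absorb.
\end{enumerate}

Several ideas here have precedents. The elements in (C) play the role of the ``cage'' in \cite{BGS}. The use of chains in (B) follows Campana and Koll\'ar, and the stabilizing finite cover appears in characteristic zero in \cite{Kol}. Passing from irreducibility to quasirandomness is in the spirit of \cite{Tao}. The coordinates in \S\ref{s:geom}, with their Weyl group symmetry, are related to those of \cite{DKP} and \cite{FG}.

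We detect giant orbits through invariant functions.

\begin{lem}\label{l:signs}
Let a group act on a finite set $\Omega$, preserving each fiber of a map $\pi$. Let $P$ be the operator that averages over these fibers. Suppose that $\|f-Pf\|\le\eps$ for every invariant $f:\Omega\to[-1,1]$. If we choose a largest orbit in each fiber, then the union of the chosen orbits has density at least $1-\eps^2$.
\end{lem}

\begin{proof}
Let $f$ take independent uniformly random signs on the orbits. Always $\|Pf\|^2\ge1-\eps^2$. If the orbits in a fiber have relative densities $p_1,p_2,\dots$, then the expected value of $(Pf)^2$ on that fiber is $\sum p_j^2\le\max p_j$. Now average over the fibers.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}: Covers, chains and mixing}\label{s:chains}

\subsection{Covers}
We work over an algebraically closed field $k$ of any characteristic. Varieties are irreducible and reduced. A \emph{generic point} is a point, with values in an algebraically closed extension field, that lies in no proper closed subset.

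A \emph{cover} of a variety $X$ is a finite \'etale cover of a dense open subset, considered up to shrinking that subset. Equivalently, it is a finite set with a continuous action of the absolute Galois group of $k(X)$. It is \emph{split} if this action is trivial. A cover can be restricted to any subvariety, over any algebraically closed extension, that meets its open set of definition. Purely inseparable extensions of $k(X)$ have no effect on covers.

A \emph{fibration} is a dominant map $\pi:X\to B$ whose generic fiber is geometrically irreducible. It induces a surjection of Galois groups, whose kernel is the Galois group of the geometric generic fiber. Hence $\pi^*\cE$ is split only if $\cE$ is. Moreover, a cover of $X$ \emph{descends along} $\pi$, i.e.\ has the form $\pi^*\cE$, if and only if it splits on the fiber through a generic point.

\begin{lem}\label{l:spec}
Let $A\to R$ be a smooth morphism of finite type with geometrically irreducible fibers, where $R$ is an integral Noetherian scheme. If a finite \'etale cover of $A$ splits on the geometric generic fiber, then it splits on every geometric fiber.
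\end{lem}

\begin{proof}
The cover splits on the generic fiber after a finite extension of the function field of $R$. Let $R'$ be the normalization of $R$ in this extension. Then $A\times_RR'$ is normal and integral, so the cover splits on all of it. Finally, $R'\to R$ is surjective.
\end{proof}

Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$ of $\GG$. Let $W$ be the Weyl group and $\cT=\GG/\mathbf N_\GG(T)$ the variety of maximal tori.

\begin{lem}\label{l:cosets}
Let $\cQ$ be a cover of $\GG$ that splits on $gH$ for a generic point $(g,H)$ of $\GG\times\cT$. Then $\cQ$ is split.
\end{lem}

\begin{proof}
Let $\GG^\circ$ be the largest open set over which $\cQ$ extends to a finite \'etale cover. By Lemma \ref{l:spec}, $\cQ$ splits on every coset $gH$ with $g$ a geometric point of $\GG^\circ$. So for each maximal torus $H$ it descends along $\GG\to\GG/H$, and hence $\GG^\circ H=\GG^\circ$. The maximal tori generate $\GG$, so $\GG^\circ=\GG$.

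Next, put $u=1+\eps s$ and consider
$$(\eps,s)\longmapsto\spmatrix{u}{(u-u^{-1})/\eps^j}{0}{u^{-1}}\in\SL_2\qquad(u\ne0),$$
where $j=2$ in characteristic $2$ and $j=1$ otherwise. For fixed $\eps\ne0$ this parametrizes a torus. It extends to $\eps=0$, where it maps the $s$-line bijectively onto the unipotent upper triangular group. By Lemma \ref{l:spec}, $\cQ$ splits on every coset of every root subgroup.

The big cell is isomorphic, via multiplication, to a product $A_1\times\dots\times A_N$ of root subgroups and $T$. On $A_1\cdots A_i$ the cover descends along the projection to $A_1\cdots A_{i-1}$, which has the inclusion as a section. By induction on $i$, it splits on the big cell.
\end{proof}

\subsection{Chains}
Let $\pi_i:X\to B_i$, $i=0,1,2$, be fibrations such that $\pi_0$ factors through both $\pi_1$ and $\pi_2$. We call this triple \emph{tight} if the following holds for every algebraically closed field $K\supseteq k(B_0)$:
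\begin{quote}
every cover of the generic fiber $X_K$ of $\pi_0$ that descends along both $\pi_1$ and $\pi_2$ is split.
\end{quote}
The fiber product of two fibrations with the same base has a unique component dominating the base, which we call the \emph{main component}. Put $\Ch_0=X$. Let $\Ch_j$ be the main component of $\Ch_{j-1}\times_{B_i}X$, formed using the last coordinate, where $i=1$ for odd $j$ and $i=2$ for even $j$. Its points are chains $(\xi_0,\dots,\xi_j)$. By induction, the last coordinate $\Ch_j\to X$ is a fibration.

\begin{lem}\label{l:chains}
If the triple is tight, then for all large $m$ the map $(\xi_0,\dots,\xi_m)\mapsto(\xi_0,\xi_m)$ is a fibration from $\Ch_m$ to the main component of $X\times_{B_0}X$.
\end{lem}

\begin{proof}
Passing to the geometric generic fiber, we may assume that $B_0$ is a point. After shrinking $X$, we may assume that $\pi_1,\pi_2$ are flat and that their non-empty fibers are geometrically irreducible. Let $\xi_0$ be a generic point of $X$ and $K=\overline{k(\xi_0)}$. Choose each $\xi_j$ generic, over the preceding points, in the appropriate fiber through $\xi_{j-1}$.

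Let $A_j\subseteq X_K$ be the locus of $\xi_j$ over $K$. By flatness $A_j=\pi_i^{-1}\bigl(\overline{\pi_i(A_{j-1})}\bigr)$. These irreducible sets increase, so they stabilize at some $A$. This is the smallest closed set that contains $\xi_0$ and is a union of fibers of both maps. It depends only on $\pi_i(\xi_0)$, for either $i$. Its field of definition is therefore purely inseparable over subfields of both $k(B_1)$ and $k(B_2)$. If that field is not $k$, there is a non-constant $f\in k(B_1)\cap k(B_2)$. For a large prime $\ell$, adjoining $f^{1/\ell}$ then contradicts tightness. So $A$ is defined over $k$, and $A=X_K$ because $\xi_0\in A$.

For large $j$ we can thus identify $K(\xi_j)$ with $K(X)$. Let $E_j=K(\xi_1,\dots,\xi_j)$, and let $L_j$ be the separable algebraic closure of $K(\xi_j)$ in $E_j$. We regard $L_j$ as a connected cover of $X_K$, and must show that it is eventually trivial.

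Let $b=\pi_i(\xi_j)=\pi_i(\xi_{j+1})$, and let $L'$ be the separable algebraic closure of $K(b)$ in $E_j$. The fields $E_j$ and $K(\xi_{j+1})$ are algebraically independent over $K(b)$, so $L_{j+1}=L'K(\xi_{j+1})$. Also $L'K(\xi_j)\subseteq L_j$. Hence the cover $L_{j+1}$ equals $\pi_i^*L'$ and is a quotient of the cover $L_j$. The degrees stabilize, and from then on the covers $L_j$ are isomorphic. They descend along both $\pi_1$ and $\pi_2$, so they are trivial.
\end{proof}

\subsection{Mixing}
A \emph{word system} consists of a set $X\subseteq\GG^N$ and three maps $\pi_0,\pi_1,\pi_2$ on it given by tuples of group words. Here $X$ is either $\GG^N$ or the locus where a fixed word equals a central element $\zeta$. The base $B_i$ is the closure of the image of $\pi_i$.

\begin{prop}\label{p:mix}
Fix a word system. Suppose that, in every characteristic including $0$ and for every $\zeta$, the set $X$ is irreducible and the $\pi_i$ form a tight triple of fibrations. Let $\zeta\in Z$, and let $P_i$ average functions on $X^F$ over the fibers of $\pi_i$. Then every $h:X^F\to[-1,1]$ satisfies
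$$\|P_2P_1h-P_0h\|\ll q^{-\delta}.$$
\end{prop}

\begin{proof}
We first explain the uniformity. The proof involves an integer $m$ from Lemma \ref{l:chains} and finitely many varieties. Choices made in characteristic $0$ spread out to all but finitely many primes, and the remaining primes can be treated one at a time. So $m$ and the complexity of these varieties are bounded in terms of $r$. We may take $F$ to be a standard Frobenius composed with a graph automorphism or with the special isogeny. Main components are $F$-stable, and an open set is made $F$-stable by intersecting its boundedly many translates. Each variety $A$ that occurs satisfies
\begin{equation}\label{e:LW}
|A^F|=q^{\dim A}\bigl(1+O(q^{-1/2})\bigr).
\end{equation}
This is the Lang--Weil estimate, except for the Suzuki and Ree groups. For those, $A$ is a fixed variety over $\mathbb F_p$, and $F$ is a fixed finite endomorphism composed with a large power of Frobenius. The Lefschetz trace formula for $F$ then holds by \cite{Fuj}. Since $F^2$ is the $q^2$-Frobenius, \eqref{e:LW} follows from Deligne's bounds \cite{Del}.

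Call two distributions \emph{close} if their total variation distance is $O(q^{-1/4})$. Let $A\to A_0$ be a fibration of relative dimension $d$. Choose a dense open $A_0^\circ$ over which it is flat with geometrically irreducible fibers, and let $N(b)$ count the points of $A^F$ above $b$. Applying \eqref{e:LW} to $A_0^\circ$, to its preimage, and to the fiber square of the preimage, we get
$$\sum_{b\in(A_0^\circ)^F}\bigl(q^{-d}N(b)-1\bigr)^2\ll q^{\dim A_0-1/2}.$$
By Cauchy--Schwarz this has two consequences.
\begin{enumerate}[(a)]
\item The image of a uniform point of $A^F$ is close to uniform on $A_0^F$.
\item Let $A'\to A_0$ be another fibration. Choose a uniform point of $(A')^F$, and then a uniform point of $A^F$ with the same image. The resulting pair is close to uniform on the $F$-fixed points of the main component of $A'\times_{A_0}A$.
\end{enumerate}

Take $m=2j+1$. Choose $\xi_0\in X^F$ uniformly, and resample it $m$ times, alternately in the fibers of $\pi_1$ and $\pi_2$. By (b), the resulting chain is close to uniform on $\Ch_m^F$. By (a) and Lemma \ref{l:chains}, $(\xi_0,\xi_m)$ is close to uniform on the main component of $X\times_{B_0}X$. By (b), so is the pair obtained by resampling $\xi_0$ once in its $\pi_0$-fiber.

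Let $R=P_1P_2P_1-P_0=(P_2P_1-P_0)^*(P_2P_1-P_0)$. Then $R^j=(P_1P_2)^jP_1-P_0$, and we have shown that $\langle h,R^jh\rangle\ll q^{-1/4}$. As $R$ is positive and $\|h\|\le1$, H\"older's inequality for the spectral measure gives
$$\|P_2P_1h-P_0h\|^2=\langle h,Rh\rangle\le\langle h,R^jh\rangle^{1/j}\ll q^{-1/(4j)}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{main1}: The generic commutator fiber}\label{s:geom}

This section establishes (A), in the following form.

\begin{prop}\label{p:tight}
In every characteristic, the maps
$$\pi_0(x,y)=[x,y],\qquad\pi_1(x,y)=(x,[x,y]),\qquad\pi_2(x,y)=(y,[x,y])$$
form a tight triple of fibrations on $X=\GG^2$, with $B_0=\GG$.
\end{prop}

The fibers of $\pi_1$ and $\pi_2$ through $(x,y)$ are $\{x\}\times y\CB_\GG(x)$ and $x\CB_\GG(y)\times\{y\}$, so these two maps are fibrations. Put $n=\dim\GG$.

\subsection{A variety of pairs of flags}
Let $\alpha_i$, $s_i$, $\omega_i$ ($1\le i\le r$) be the simple roots, simple reflections and fundamental weights. Let $\GG_i\cong\SL_2$ be generated by the root subgroups for $\pm\alpha_i$. For a set $I$ of indices, let $\mathbf P_I\supseteq B$ and $\mathbf P_I^-\supseteq B^-$ be the parabolic subgroups obtained by adjoining the $\GG_i$ with $i\in I$.

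Let $\Delta_i\in k[\GG]$ be the principal minor defined by $\Delta_i(u^-tu)=\omega_i(t)$. It is the highest weight matrix coefficient of the $i$th fundamental representation. Thus it is left and right invariant under $\GG_j$ for $j\ne i$. For $m,m'\in\GG_i$, the value $\Delta_i(mgm')$ is bilinear in the first row of $m$ and the first column of $m'$.

Let $\cP=\GG/B^-\times\GG/B$, whose open $\GG$-orbit is $\GG/T$. Define
$$\bY=\{(c,gB^-,hB)\in\GG\times\cP:\ \Delta_i(g^{-1}ch)=\Delta_i(g^{-1}h)\text{ for all }i\}.$$
The part of $\bY$ over the open orbit is
$$\cY=\{(c,gT):g^{-1}cg\in U^-U\}\cong(\GG\times U^-\times U)/T.$$
Its complement is the union of the loci $\cD_i$ defined by $\Delta_i(g^{-1}h)=0$. Let $p_i$ be the projection of $\bY$ onto its image in $\GG\times\GG/\mathbf P^-_{\{i\}}\times\GG/\mathbf P_{\{i\}}$. Finally, split the nodes of the Dynkin diagram into two sets $I,J$, neither containing adjacent nodes, and put
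$$M=\GG/\mathbf P_I^-\times\GG/\mathbf P_J.$$

\begin{lem}\label{l:Y}
\begin{enumerate}[\rm(i)]
\item $\bY$ is irreducible, and each $\cD_i$ is a prime divisor.
\item The projection $\bY\to\GG\times M$ is birational.
\item The generic fiber of $p_i$ is a smooth projective curve of genus $0$. Its points outside $\cY$ form a non-empty subset of $\cD_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The fibers of $\bY\to\cP$ are translates of fibers of $\Delta=(\Delta_1,\dots,\Delta_r):\GG\to\mathbb A^r$. On a cell $B^-wB$, the function $\Delta_i$ vanishes if $s_i$ occurs in a reduced word for $w$. Otherwise it is a non-zero multiple of $\omega_i$ of the torus coordinate. Suppose that exactly $e$ coordinates of $v\in\mathbb A^r$ vanish. Then $\Delta^{-1}(v)$ meets only the cells for which $w$ involves exactly those $e$ reflections. It meets each of them in an irreducible set of codimension $\ell(w)+r-e\ge r$ in $\GG$. For $e\le1$ there is only one such cell.

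As $\bY$ is locally defined by $r$ equations, each of its components must dominate $\cP$. Hence $\bY$ is the closure of $\cY$. Likewise, each component of $\cD_i$ dominates the closure of the $\GG$-orbit in $\cP$ indexed by $s_i$. The fibers over that orbit are irreducible, so $\cD_i$ is irreducible.

(ii) The fibers of $\cP\to M$ are products of $r$ projective lines. On such a fiber, the $i$th equation is linear on the $i$th line and does not involve the others. So each fiber of $\bY\to\GG\times M$ is a product of lines and reduced points. Both varieties have dimension $2n-2r$, so the generic fiber is one reduced point.

(iii) Let $(c,gT)$ be generic in $\cY$, and write $g^{-1}cg=u^-u$ with
\begin{equation}\label{e:ab}
u^-=v^-\spmatrix10a1,\qquad u=\spmatrix1b01v,\qquad c_i:=\spmatrix10a1\spmatrix1b01\in\GG_i.
\end{equation}
Here $v^-$ and $v$ lie in the unipotent radicals of $\mathbf P^-_{\{i\}}$ and $\mathbf P_{\{i\}}$. The points $(gm_1B^-,gm_2B)$ with $m_1,m_2\in\GG_i$ are parametrized by the lines $\ell^-=m_1[0:1]$ and $\ell^+=m_2[1:0]$. They satisfy all equations but the $i$th, which says that the upper left entry of $m_1^{-1}(c_i-1)m_2$ vanishes. Since $\det(c_i-1)=-ab\ne0$, the fiber is the smooth curve
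\begin{equation}\label{e:curve}
\ell^-=(c_i-1)\ell^+.
\end{equation}
It leaves $\cY$ exactly where $\ell^-=\ell^+$, that is, at the eigenlines of $c_i$. These points lie in $\cD_i$.
\end{proof}

Call a closed subset of $\bY$ \emph{vertical} if, for every $i$, it does not dominate $p_i(\bY)$.

\begin{lem}\label{l:vertical}
No vertical prime divisor of $\bY$ dominates $\GG$.
\end{lem}

\begin{proof}
Let $\mathcal R$ be a vertical prime divisor. By Lemma \ref{l:Y}(iii) it is not one of the $\cD_i$, so it meets $\cY$. As $\GG$ is simply connected, $k[\GG\times U^-\times U]$ is a unique factorization domain with only constant units. So $\mathcal R\cap\cY$ is the zero set of an element $f$ of this ring that is semi-invariant under $T$.

Let $\theta$ be a Chevalley involution, which inverts $T$ and interchanges opposite root subgroups. The map
$$\iota(g,u^-,u)=\bigl(\theta(g),\theta(u)^{-1},\theta(u^-)^{-1}\bigr)$$
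induces the automorphism $(c,gT)\mapsto(\theta(c)^{-1},\theta(g)T)$ of $\cY$, which permutes the fibers of each $p_i$. The functions $f$ and $f\circ\iota$ have opposite weights. Their product $\psi$ is therefore a non-zero regular function on $\cY$, with vertical zero set.

On the scheme-theoretic generic fiber of $p_i$, the function $\psi$ has no zero or pole outside $\cD_i$. Since $\cD_i$ is irreducible, it meets this smooth projective curve in a single closed point, namely its own generic point. A principal divisor has degree zero, so $\psi$ has no pole there either. Thus $\psi$ is regular at the generic point of every $\cD_i$, and hence on the normalization of $\bY$. The latter is proper over $\GG$, so $\psi$ is algebraic over $k(\GG)$. Its zero set therefore does not dominate $\GG$.
\end{proof}

\subsection{Coordinates on $B_1$}
For $(c,gT)\in\cY$ with $g^{-1}cg=u^-u$, and $t\in T$, put
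$$\sigma(gT,t)=g\,u^-t\,g^{-1}.$$
The statement that $(c,gT)\in\cY$ and $x=\sigma(gT,t)$ is equivalent to
\begin{equation}\label{e:sigma}
g^{-1}xg\in U^-t\qquad\text{and}\qquad g^{-1}c^{-1}xg\in Ut.
\end{equation}
If $t$ is regular, then $x$ and $c^{-1}x$ are both conjugate to $t$, so $(x,c)\in B_1$. Moreover, \eqref{e:sigma} then shows that $c,x,t$ determine $gB^-$ and $gB$, and hence $gT$.

Conversely, let $(x,y)$ be generic in $\GG^2$, let $c=[x,y]$, and let $t\in T$ be any conjugate of $x$. We can write
\begin{equation}\label{e:factor}
x=g_0tg_0^{-1},\qquad g_0^{-1}yg_0=n^-\beta\quad(n^-\in U^-,\ \beta\in B),\qquad g:=g_0n^-.
\end{equation}
As $c^{-1}x=yxy^{-1}$, we have $g^{-1}xg=(n^-)^{-1}tn^-$ and $g^{-1}c^{-1}xg=\beta t\beta^{-1}$. So \eqref{e:sigma} holds.

Thus $\cY\times T$ dominates $B_1$. By Lemma \ref{l:Y}(ii), $\cY\times T\to\GG$ is a fibration. Hence so are $B_1\to\GG$ and $\pi_0:X\to\GG$.

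\subsection{Proof of Proposition \ref{p:tight}}
Let $K\supseteq k(\GG)$ be algebraically closed, and let $c\in\GG(K)$ be the resulting generic point. Let $Y\subseteq\overline Y$ be the fibers of $\cY\subseteq\bY$ over $c$. Let $V$ be the variety of regular $x$ that are conjugate to $c^{-1}x$; it is open in the fiber of $B_1$ over $c$. The map $\sigma:Y\times T\dashrightarrow V$ is dominant, and both sides have dimension $n-r$.

A cover of $X_K$ that descends along $\pi_1$ comes from a cover $\cF$ of $V$. If it also descends along $\pi_2$, then
\begin{equation}\label{e:hyp}
\cF\text{ splits on }x\CB_\GG(y)\text{ for every generic point }(x,y)\text{ of }X_K.
\end{equation}
We must deduce that $\cF$ is split.

\smallskip
\emph{Step 1. We have $\sigma^*\cF=\pr^*\cE$ for a cover $\cE$ of $Y$, where $\pr:Y\times T\to Y$ is the projection.}

Take a generic point $(x,y)$ of $X_K$ with values in $K'$, and use the notation \eqref{e:factor}. Let $\cO=K'[[\eps]]$, and let $\lambda$ be a cocharacter of $T$ with $\langle\alpha_i,\lambda\rangle<0$ for all $i$. Put $y_\eps=y\,g_0\lambda(\eps)g_0^{-1}$. The pair $(x,y_\eps)$ lies in $X_K$. It is defined over $K'[\eps^{\pm1}]$ and specializes to $(x,y)$ at $\eps=1$, so it is generic. We have
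$$g^{-1}y_\eps g=\beta\,\lambda(\eps)\,n^-.$$

Consider the points of $(\GG/B)(\cO)$ that reduce to the base point. They form a complete metric space for the $\eps$-adic metric. The element $n^-$ maps this disc isometrically into $U^-(\cO)B/B$. Then $\lambda(\eps)$ contracts it strictly into the original disc, and $\beta$ acts isometrically on that disc. So $g^{-1}y_\eps g$ has a fixed point in the disc. In the same way, its inverse $(n^-)^{-1}\lambda(\eps)^{-1}\beta^{-1}$ fixes a point of $(\GG/B^-)(\cO)$ that reduces to the base point.

The two fixed points form an $\cO$-point of the open orbit $\GG/T$. Its stabilizer is a maximal torus over $\cO$ reducing to $T$. Conjugating by $g$, we obtain a torus $\mathcal H$ over $\cO$ with generic fiber $\CB_\GG(y_\eps)$ and special fiber $gTg^{-1}$.

The map $s\mapsto xs$ sends the generic fiber of $\mathcal H$, and hence all of $\mathcal H$, into the closure of $V$. The preimage of the open set on which $\cF$ is defined contains the identity section. By \eqref{e:hyp} and Lemma \ref{l:spec}, applied to this preimage, $\cF$ splits on
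$$x\cdot gTg^{-1}=\sigma(\{gT\}\times T).$$
Since $x=\sigma(gT,t)$ is generic in $V$, the point $(gT,t)$ is generic in $Y\times T$. So $\sigma^*\cF$ descends along $\pr$.

\smallskip
\emph{Step 2. The cover $\cE$ descends along every $p_i$.}

Let $(gT,t)$ be generic, put $x=\sigma(gT,t)$ and $\alpha=\alpha_i(t)$, and use the notation \eqref{e:ab}. The components of $g^{-1}xg$ and $g^{-1}c^{-1}xg$ in the Levi subgroup $T\GG_i$ act on $\PP^1$ by
$$\spmatrix{\alpha}{0}{a\alpha}{1}\qquad\text{and}\qquad\spmatrix{\alpha}{-b}{0}{1}.$$
The first fixes $[0:1]$ and $[\alpha-1:a\alpha]$. The second fixes $[1:0]$ and $[b:\alpha-1]$. As $\alpha$ is generic, there is $m\in\GG_i$ with $m[0:1]=[\alpha-1:a\alpha]$ and $m[1:0]=[b:\alpha-1]$. Passing to the other fixed point replaces $t$ by $s_i(t)$, and $m$ normalizes the unipotent radicals of $\mathbf P^-_{\{i\}}$ and $\mathbf P_{\{i\}}$. So \eqref{e:sigma} holds for $gm$ and $s_i(t)$. In other words,
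$$\tau(gT,t):=(gmT,s_i(t))$$
is a rational self-map of $Y\times T$ with $\sigma\circ\tau=\sigma$. It is dominant because $\sigma$ is generically finite. Therefore $(\pr\circ\tau)^*\cE\cong\pr^*\cE$, and this cover splits on $\{gT\}\times T$.

Now fix a generic fiber $C$ of $p_i$ in $\overline Y$, defined over an algebraically closed field $K'$, and take $gT$ generic on $C$ over $K'$. Identify $C$ with $\PP^1$ by the coordinate $\ell^+$ in \eqref{e:curve}, so that $gT=[1:0]$. We have shown that $\cE|_C$ splits after pulling back along
$$T\to C,\qquad t\mapsto[b:\alpha_i(t)-1].$$
A non-trivial character of $T$ is a fibration onto $\mathbb G_m$ followed by a power map. Hence $\cE|_C$ is unramified outside the two omitted points
$$[0:1]=(c_i-1)[1:0],\qquad[b:-1]=(c_i^{-1}-1)[1:0].$$
Changing the point $gT$ on $C$ conjugates $c_i$ along with the coordinate. So $c_i^{\pm1}-1$ define two automorphisms of $C$ that do not depend on $gT$, and are defined over $K'$. The omitted points are the images of a generic point under these automorphisms, so they are not defined over $K'$. But every branch point of $\cE|_C$ is defined over $K'$. Thus $\cE|_C$ is an unramified cover of $\PP^1$, and it is split.

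\smallskip
\emph{Step 3. The cover $\cE$ is split.}

By Lemma \ref{l:Y}(ii), $\overline Y\to M_K$ is proper and birational, so we can view $\cE$ as a cover of $M_K$. A smooth projective rational variety is simply connected \cite[XI.1.2]{SGA}. If $\cE$ is not split, then by purity \cite[X.3]{SGA} it is ramified along a prime divisor of $M_K$. The map $\overline Y\to M_K$ is an isomorphism at the generic point of the strict transform $R$ of this divisor, so $\cE$ is ramified along $R$.

By Step 2, $\cE$ is \'etale over the preimage of a dense open subset of $p_i(\overline Y)$. So $R$ dominates no $p_i(\overline Y)$. By spreading out and specializing, there is a divisor with this property over $\overline{k(\GG)}$. The closure of its image in $\bY$ is a vertical divisor that dominates $\GG$, contrary to Lemma \ref{l:vertical}.

\smallskip
\emph{Step 4. The cover $\cF$ is split.}

Let $\mathcal W$ be the \'etale $W$-torsor over the regular locus of $\GG$ whose fiber at $x$ is the set of conjugates of $x$ in $T$. It is defined over $k$. By \eqref{e:sigma} and \eqref{e:factor}, the map $(gT,t)\mapsto(\sigma(gT,t),t)$ from $Y\times T$ to $\mathcal W|_V$ is bijective over a generic point of $V$. So $\mathcal W|_V$ is connected, and $K(Y\times T)$ is purely inseparable over its function field.

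By Steps 1 and 3, $\cF$ splits on $\mathcal W|_V$. Hence $\cF=\cQ|_V$, where $\cQ$ is the cover of the regular locus associated with $\mathcal W$ and a finite $W$-set. The cover $\cQ$ is defined over $k$, and a generic point of $X_K$ is a generic point of $\GG^2$ over $k$. By \eqref{e:hyp} and Lemma \ref{l:cosets}, $\cQ$ is split, and so is $\cF$. \qed

\section{Proof of Theorem \ref{main1}: From torus moves to Nielsen moves}\label{s:nielsen}

Call $x\in G$ \emph{good} if $\CB_G(x)=\langle x\rangle Z$, and let $\mu$ be the density of the good elements.

\begin{lem}\label{l:good}
We have $\mu\gg1/\log q$.
\end{lem}

\begin{proof}
There is an $F$-stable maximal torus $H$ with $H^F/Z$ cyclic. In the classical types, use a cyclic maximal torus of order $q^{r+1}\pm1$ in the general linear or unitary group, or of order $q^r\pm1$ in the symplectic or connected orthogonal group. For the corresponding torus $H$ of $\GG$, the group $H^F/Z$ is a section of this cyclic group. The exceptional groups have cyclic maximal tori of the following orders, where $\Phi_d$ is the $d$th cyclotomic polynomial at $q$ (see \cite{DF,KS}):
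$$\begin{array}{c|c|c|c|c|c|c}
{}^2B_2,\ {}^2G_2&G_2&{}^3D_4,\ F_4&E_6&{}^2E_6&E_7&E_8\\\hline
q^2-1&\Phi_6&\Phi_{12}&\Phi_9&\Phi_{18}&q^7-1&\Phi_{30}
\end{array}$$
and $q^4+\sqrt2q^3+q^2+\sqrt2q+1$ for ${}^2F_4$.

For large $q$ no root is trivial on $H^F$ \cite[\S3.6]{Car}. So every $x\in H^F$ that generates $H^F/Z$ is regular, and hence good. These elements have density $\gg1/\log q$ in $H^F$. Each lies in a unique maximal torus, and $H$ has at least $|G|/(|W||H^F|)$ conjugates under $G$.
\end{proof}

Let $\gamma$ be $1/\mu$ times the indicator function of the good elements. Define $\gamma_1(x,y)=\gamma(x)$ and $\gamma_2(x,y)=\gamma(y)$ on $G^2$. Let $Q_1$ and $Q_2$ be the orthogonal projections that average over the sets $\{x\}\times y\langle x\rangle$ and $x\langle y\rangle\times\{y\}$, respectively. Put $\eta=\mu^{-1/2}q^{-1/8}$.

\begin{lem}\label{l:second}
We have $\|Q_1\gamma_2-1\|=\|Q_2\gamma_1-1\|\ll\eta$.
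\end{lem}

\begin{proof}
The two norms agree by symmetry. Write $\gamma-1=\sum_{\chi\ne1}a_\chi\chi$, so that $\sum|a_\chi|^2\le1/\mu$. Let $o(x)$ be the order of $xZ$ in $S$. By \eqref{e:chars},
\begin{align*}
\|Q_1\gamma_2-1\|^2&=\EE_x\,\EE_{z\in\langle x\rangle}\,\EE_y\,(\gamma(y)-1)(\gamma(yz)-1)\\
&=\EE_x\,\EE_{z\in\langle x\rangle}\sum_{\chi\ne1}|a_\chi|^2\frac{\chi(z)}{\chi(1)}\ \ll\ \mu^{-1}\Bigl(q^{-1/2}+\EE_x\frac1{o(x)}\Bigr).
\end{align*}
At most $j^r$ semisimple classes consist of elements of order $j$, and each regular class has density $O(q^{-r})$. Since $|Z|\le r+1$, the elements with $o(x)\le q^{1/4}$ have density $\ll q^{-1/2}+q^{(r+1)/4-r}\ll q^{-1/2}$. So $\EE_x(1/o(x))\ll q^{-1/4}$.
\end{proof}

Let $\Lambda$ be the group of permutations of $G^2$ generated by the moves $(x,y)\mapsto(x,yx)$ and $(x,y)\mapsto(xy,y)$, and by multiplication by $Z^2$. It preserves $[x,y]$. Let $O(c)$ be a largest $\Lambda$-orbit of pairs with commutator $c$.

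\begin{prop}\label{p:giant}
The union of the sets $O(c)$ has density $1-O(q^{-\delta})$ in $G^2$.
\end{prop}

\begin{proof}
Let $P_0,P_1,P_2$ be the averaging operators for the triple of Proposition \ref{p:tight}. Let $f:G^2\to[-1,1]$ be $\Lambda$-invariant. Then $h=f-P_0f$ is $\Lambda$-invariant, $|h|\le2$, and $P_0h=0$. Put $h_i=h\gamma_i$, so that $|h_i|\le2/\mu$.

If $x$ is good, then $\{x\}\times y\CB_G(x)$ lies in one $\Lambda$-orbit. Hence $P_1h_1=h_1$, and similarly $P_2h_2=h_2$. Also $Q_ih_i=h_i$ and $Q_ih=h$. As $h$ is invariant, $Q_1h_2=h\cdot Q_1\gamma_2$ and $Q_2h_1=h\cdot Q_2\gamma_1$. By Lemma \ref{l:second}, both are within $O(\eta)$ of $h$ in norm. Therefore
\begin{align*}
\langle h_1,h_2\rangle=\langle h_1,Q_1h_2\rangle&=\langle h_1,h\rangle+O(\eta/\mu)\\
&=\langle Q_2h_1,h\rangle+O(\eta/\mu)=\|h\|^2+O(\eta/\mu).
\end{align*}
On the other hand $\|P_0h_1\|=\|P_0(Q_2h_1-h)\|\ll\eta$. So Propositions \ref{p:mix} and \ref{p:tight} give
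$$|\langle h_1,h_2\rangle|=|\langle P_2P_1h_1,h_2\rangle|\ll\eta/\mu+q^{-\delta}/\mu^2.$$
By Lemma \ref{l:good}, $\|h\|\ll q^{-\delta}$ with a smaller $\delta$. Now apply Lemma \ref{l:signs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\cX$ be the set of presentations $\varphi$ whose $\Aut^+(F_2)$-orbit contains more than half of all homomorphisms $\psi$ with $c(\psi)\in c(\varphi)^G$. This set is $\Aut(F_2)$-invariant, and it contains at most one $\Aut^+(F_2)$-orbit for each class. Since automorphisms of determinant $-1$ invert the class, both equivalences follow.

Each $\Lambda$-orbit is the full preimage of a subset of $S^2$ contained in one $\Aut^+(F_2)$-orbit. The orbit of a presentation is also closed under conjugation by $S$. So $\cX$ contains the image of every generating pair lying in a set $O(c)$ that fills more than half of its fiber. The other fibers have total density $O(q^{-\delta})$ by Proposition \ref{p:giant}, and the non-generating pairs have density $O(q^{-1})$. Hence $\cX$ has density $1-O(q^{-\delta})$.
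\end{proof}

\section{Proof of Theorem \ref{main2}: Surfaces of higher genus}\label{s:genus}

Let $\Lambda_g$ be the group of permutations of $G^{2g}$ generated by multiplication by $Z^{2g}$ and by the automorphisms of the free group that fix the word $\prod[x_i,y_i]$. These automorphisms induce elements of $\Aut^+(\Pi_g)$. Put
$$\Omega_{g,\zeta}=\Bigl\{(x_1,y_1,\dots,x_g,y_g)\in G^{2g}:\prod[x_i,y_i]=\zeta\Bigr\}.$$
We call each pair $(x_i,y_i)$ a \emph{handle}. Implied constants may now depend on $g$.

Given all handles but one, the number of ways to complete them to a point of $\Omega_{g,\zeta}$ is $|G|\nu(c)$, where $c$ is the required commutator. If the given handles are uniform, the distribution of $c$ has a density of norm at most $\|\nu\|$. By \eqref{e:nu} and Cauchy--Schwarz we obtain:
\begin{equation}\label{e:marginal}
\parbox{0.85\textwidth}{$|\Omega_{g,\zeta}|=(1+O(q^{-1/2}))|G|^{2g-1}$, and any $g-1$ handles of a uniform point of $\Omega_{g,\zeta}$ are within $O(q^{-1/2})$ of uniform in total variation.}
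\end{equation}
In particular, almost all points of $\Omega_{g,\zeta}$ give epimorphisms. So it suffices to find a $\Lambda_g$-orbit of density $1-O(q^{-\delta})$ in $\Omega_{g,\zeta}$.

\subsection{Two handles}
Write the points of $\GG^4$ as $(x,y,z,v)$, and put
$$e=[x,y][z,v],\qquad z'=vzv^{-1},\qquad z_0=y^{-1}zy,\qquad d=[x,y]z=ez'.$$
We treat two cases together:
\begin{enumerate}[(a)]
\item $X=\GG^4$;
\item $X$ is the locus $e=\zeta$, and $r\ge2$.
\end{enumerate}
In case (b) every component of $X$ has dimension at least $3n$. So \eqref{e:marginal} and the Lang--Weil estimate show that $X$ is irreducible in every positive characteristic, and hence also in characteristic $0$. Define
$$\pi_0=(e,z'),\qquad\pi_1=(e,z',z),\qquad\pi_2=(e,z',z_0).$$
The substitution
$$\phi(x,y,z,v)=(xz_0^{-1},\ z_0yz_0^{-1},\ z_0,\ vy)$$
is an automorphism of the free group. It fixes $z'$, and it fixes $d$ because $[xz_0^{-1},z_0yz_0^{-1}]z_0=xyx^{-1}z_0y^{-1}=[x,y]z$. So it fixes $e$, it lies in $\Lambda_2$, and $\pi_2=\pi_1\circ\phi$.

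\begin{lem}\label{l:tight2}
In both cases, $\pi_0,\pi_1,\pi_2$ form a tight triple of fibrations.
\end{lem}

\begin{proof}
Take a generic triple $(e,z',z)$ with $z$ conjugate to $z'$, and with $e=\zeta$ in case (b). The element $ez'z^{-1}$ is then generic in $\GG$. The fiber of $\pi_1$ over this triple is the product of the variety $[x,y]=ez'z^{-1}$ and a coset of $\CB_\GG(z)$. It is irreducible by Proposition \ref{p:tight}. So $\pi_1$ and $\pi_2$ are fibrations. The generic fiber of $B_1\to B_0$ is the conjugacy class of $z'$, so $\pi_0$ is a fibration too.

Let $\rho=x^{-1}d=yx^{-1}y^{-1}z$. For $s\in\CB_\GG(\rho)$, the move
\begin{equation}\label{e:flow}
(x,y,z,v)\mapsto(x,\ sy,\ szs^{-1},\ vs^{-1})
\end{equation}
fixes $d$, $z'$ and $z_0$. So it stays in a fiber of $\pi_2$. We claim that $\rho$ is generically regular and that
\begin{equation}\label{e:dom}
(\pi_1,\CB_\GG(\rho)):X\dashrightarrow B_1\times\cT\quad\text{is dominant.}
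\end{equation}

Let $D$ be the variety of pairs $(d,z)$: all of $\GG^2$ in case (a), and the pairs with $z$ regular and $d$ conjugate to $\zeta z$ in case (b). It is enough to find, for generic $(d,z)\in D$, a regular $t\in T$ such that $dt$ and $zt$ are conjugate. Indeed, we then take $x=dt$ and $y$ with $yxy^{-1}=zt$. This gives $[x,y]z=d$ and $\rho=t^{-1}$, and \eqref{e:dom} follows by conjugation.

The condition that $dt$ and $zt$ have the same image in $T/W\cong\mathbb A^r$ consists of $r$ equations on $D\times T$. Suppose it has a solution with $t$ and $zt$ regular that is isolated in its fiber over $D$. Then a component through this solution dominates $D$, as required.

Let $w$ be a Coxeter element. Take $z,t\in T$ with $t$ and $zt$ regular, and put $d=w(zt)t^{-1}$. As $zt$ has trivial stabilizer in $W$, the fiber near $t$ is given by $dt'=w(zt')$. It is finite, since $1$ is not an eigenvalue of $w$. This settles case (a).

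In case (b), choose $t_0\in T$ with $w(t_0)t_0^{-1}=\zeta$. Take $z\in T$ generic and $t=w(z)t_0$. Then $t$ is regular and $d=\zeta w^2(z)$, so $(d,z)\in D$. It remains to see that $zt=zw(z)t_0$ is regular. Otherwise a root would vanish on the image of $1+w$ in the complexified cocharacter space. But $w$ has an eigenvector lying on no root hyperplane, with eigenvalue $e^{2\pi i/h}$, where $h$ is the Coxeter number. Since $r\ge2$, we have $h>2$, and this eigenvector lies in the image of $1+w$. This proves \eqref{e:dom}.

Now consider a cover of $X_K$ that descends along both $\pi_1$ and $\pi_2$. It comes from a cover $\cQ$ of the conjugacy class of $z'$. By \eqref{e:flow} and \eqref{e:dom}, $\cQ$ splits on $\{szs^{-1}:s\in H\}$ for generic $(z,H)$. Its pullback under the fibration $g\mapsto gz'g^{-1}$ splits on $Hg=g(g^{-1}Hg)$ for generic $(g,H)$. By Lemma \ref{l:cosets}, $\cQ$ is split.
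\end{proof}

We write $f\approx f'$ if $\|f-f'\|\ll q^{-\delta}$.

\begin{lem}\label{l:two}
In both cases, every $\Lambda_2$-invariant $f:X^F\to[-1,1]$ satisfies $f\approx\EE[f\mid e]$.
\end{lem}

\begin{proof}
The function $f$ is constant on each set $O(c_1)\times O(c_2)$. By Proposition \ref{p:giant} and \eqref{e:marginal}, it follows that $f\approx f_e([z,v])$ for some functions $f_e:G\to[-1,1]$. Since $[z,v]=z(z')^{-1}$, this gives $f\approx P_1f$. As $f\circ\phi=f$, also $f\approx P_2f$. Proposition \ref{p:mix} and Lemma \ref{l:tight2} now give $f\approx P_0f$. Thus $f_e([z,v])$ is within $O(q^{-\delta})$ of a bounded function of $(e,z')$.

By \eqref{e:nu} and \eqref{e:marginal}, we may suppose, at a cost $O(q^{-1/2})$ in total variation, that $(z,v)$ is uniform and independent of $e$. It then suffices to show that every $h:G\to[-2,2]$ of mean zero satisfies
$$\bigl\|\EE[h([z,v])\mid z']\bigr\|^2\ll q^{-1/2}.$$
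Let $\cK$ be a conjugacy class and $h_\cK(g)=\EE_{z\in\cK}h(zg)$. For $z'\in\cK$, the conditional expectation is $h_\cK((z')^{-1})$. So the contribution of $\cK$ is at most
$$\|h_\cK\|^2=\sum_{\chi\ne1}\|h_\chi\|^2\,\frac{|\chi(\cK)|^2}{\chi(1)^2},$$
where the $h_\chi$ are the isotypic components of $h$. By orthogonality, the sum of $|\chi(\cK)|^2$ over the regular classes is at most $(q+1)^r$. By \eqref{e:chars}, these classes contribute $O(q^{-r})$ in total. The non-regular $z'$ contribute $O(q^{-1/2})$.
\end{proof}

Case (b) and Lemma \ref{l:signs} prove Theorem \ref{main2} for $g=2$.

\subsection{The case $g\ge3$}
For $e\in G$, let $O_2(e)$ be a largest $\Lambda_2$-orbit of quadruples with $[x,y][z,v]=e$. By case (a) and Lemma \ref{l:signs}, these orbits cover a proportion $1-O(q^{-\delta})$ of $G^4$.

Let $f:\Omega_{g,\zeta}\to[-1,1]$ be $\Lambda_g$-invariant. Put $c_i=[x_i,y_i]$ and $d_j=c_1\cdots c_j$. For each $1\le j\le g-1$, the function $f$ is constant on the sets
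$$O(c_1)\times\dots\times O(c_{j-1})\times O_2(c_jc_{j+1})\times O(c_{j+2})\times\dots\times O(c_g).$$
Since $g-1\ge2$, \eqref{e:marginal} shows that these sets cover a proportion $1-O(q^{-\delta})$ of $\Omega_{g,\zeta}$. Hence $f\approx f_j(d_1,\dots,d_{g-1})$ for a function $f_j:G^{g-1}\to[-1,1]$ that does not depend on its $j$th variable.

By \eqref{e:nu} and \eqref{e:marginal}, $(d_1,\dots,d_{g-1})$ is within $O(q^{-1/2})$ of uniform. So $f_1\approx f_j$ on $G^{g-1}$ for every $j$. Averaging over the variables one at a time, we see that $f_1$, and hence $f$, is within $O(q^{-\delta})$ of a constant. Lemma \ref{l:signs} gives an orbit of density $1-O(q^{-\delta})$, and Theorem \ref{main2} is proved. \qed

\end{document}
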